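\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Uniform damping estimates and stability of viscous roll waves in the inviscid limit}
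\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Johnson-Noble-Rodrigues-Yang-Zumbrun computed the spectral stability diagram of Dressler's discontinuous roll waves, with the aim of explaining the numerically observed stability of roll waves of the viscous Saint-Venant equations. We prove that the inviscid diagram does govern the viscous one. For every Froude number $F>2$ and every amplitude, viscous roll waves near a diffusively spectrally stable Dressler wave are diffusively spectrally stable, hence nonlinearly stable, once the viscosity $\nu$ is small. Those near an unstable Dressler wave are unstable. The main obstacle is the infinite-dimensional kernel of the inviscid problem. We show that viscosity unfolds it into a loop of spectrum exponentially small in $1/\nu$, compute the exponent, and prove that inviscid stability forces the loop to lie on the stable side. High frequencies are excluded, with no spectral hypothesis, by a damping estimate uniform in $\nu$.
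\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In \cite{JNRYZ}, building on work of Noble \cite{N}, Johnson, Noble, Rodrigues, Yang, and Zumbrun obtain the spectral stability diagram of the discontinuous roll waves found by Dressler \cite{D} in inviscid inclined shallow-water flow. Their main motivation is the viscous Saint-Venant system, which in Lagrangian mass coordinates reads
\be\label{sv}
\tau_t-u_x=0,\qquad
u_t+\Big(\frac{\tau^{-2}}{2F^2}\Big)_x=1-\tau u^2+\nu(\tau^{-2}u_x)_x .
\ee
Here $h=1/\tau$ is the fluid height, $u>0$ the velocity, $F>2$ the Froude number, and $\nu$ the viscosity.

For $\nu>0$, the passage from spectral to nonlinear stability of periodic waves of \eqref{sv} is well understood \cite{JZN,JNRZ,RZ1}. It rests on nonlinear damping estimates, for which Zumbrun \cite{Z2} has given a simpler route applying to these waves as well as to those of the Lugiato-Lefever equation. All such results take diffusive spectral stability as input. For \eqref{sv}, this input has been established rigorously near the onset $F=2$, in part by computer-assisted proof \cite{B,BJNRZ}. Away from onset, the evidence is numerical. The stable waves computed in \cite{BJNRZ} resemble Dressler waves, and the explicit inviscid low-frequency stability boundary of \cite{JNRYZ} closely matches its computed viscous counterpart. For this reason the inviscid problem is proposed in \cite{JNRYZ} as an organizing center for the viscous one. This raises the following question.

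\medskip
{\it Does spectral stability of a Dressler wave imply stability of the nearby viscous roll waves?}
\medskip

There is good reason for doubt. As shown in \cite{JNRYZ}, the inviscid periodic Evans-Lopatinsky determinant vanishes at $\lambda=0$ for {\it every} Floquet exponent $\xi$. An entire spectral curve thus sits at the origin, and viscosity could move it to either side. Moreover, each period contains both a shock layer and a sonic point, where the eigenvalue equations have a turning point. Finally, there is a range of frequencies $1\ll|\lambda|\lesssim 1/\nu$ about which convergence on compact sets says nothing.

Here we answer the question in the affirmative, for all $F>2$ and all amplitudes. We show that, as $\nu\to0$:

(i) There is no unstable spectrum outside a ball independent of $\nu$ (Proposition \ref{hf}).

(ii) On bounded sets, a suitably normalized viscous Evans function converges to the inviscid determinant (Proposition \ref{conv}).

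(iii) The inviscid kernel unfolds into a loop
\[
\lambda_1(\xi)\sim-\frac{F(F-2)}{3d_*}\Big(k_+(e^{i\xi}-1)+k_-(e^{-i\xi}-1)\Big),
\qquad k_\pm=e^{-(FI_\pm+o(1))/\nu},
\]
where $I_\pm>0$ and $d_*$ are explicit functions of the Dressler wave, and we assume $d_*\ne0$ (Theorem \ref{loop}).

The set $d_*=0$ is the low-frequency boundary of \cite{JNRYZ}, and inviscid stability forces $d_*<0$. Thus, {\it the loop is invisible at every algebraic order in $\nu$, yet lies on the stable side whenever the Dressler wave is stable.} Together, (i)--(iii) give our main result, Theorem \ref{main}: {\it diffusive spectral stability of a Dressler wave implies diffusive spectral stability of the nearby viscous waves for small $\nu$, and inviscid instability implies viscous instability.} Nonlinear stability then follows from \cite{JZN,RZ1}.

We emphasize that inviscid spectral stability is a hypothesis here. It concerns a $2\times2$ ODE independent of $\nu$, and has been mapped out numerically in \cite{JNRYZ}; we do not prove it for any particular wave. Statements (i)--(iii) do not use it.

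\section{Comparison of techniques}\label{s:comparison}

\subsection{Fronts vs. periodic waves}
For a single shock, the Lopatinsky determinant is the low-frequency limit of the viscous Evans function \cite{ZS}. The closest analogs of our result known to us concern fronts: Zumbrun's study of detonations in the ZND limit \cite{Z1}, and the work of Blochas-Rodrigues on scalar Riemann shocks \cite{BR}. In those problems there is no curve of spectrum collapsed at the origin.

Viscous roll waves, constructed for small $\nu$ by H\"arterich \cite{H}, are canard cycles (see \cite{KS}). At $\lambda=0$ their turning point is resonant in the sense of Ackerberg-O'Malley \cite{AO}. One might therefore expect to need exponential asymptotics for the full eigenvalue problem. We avoid this by using that the Evans function is a cubic polynomial in the Floquet multiplier, whose roots at $\lambda=0$ are known exactly. Convergence without a rate, together with one Wronskian computation, then determines the loop.

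\subsection{Fixed vs. uniform damping}
Damping estimates for roll waves were obtained in \cite{RZ1} for fixed $\nu>0$, and, at the linear level, in \cite{RZ2} for $\nu=0$. We need a high-frequency bound that is uniform in $\nu$. As advocated in \cite{Z2}, we choose the variables for this purpose independently of those used at low frequency. They are integrated variables built on the effective velocity, as in the work of Matsumura-Wang \cite{MW} and Vasseur-Yao \cite{VY} on large viscous shocks. In these variables the shock layer contributes with a good sign.

The resulting energy dissipates the acoustic family that crosses the shocks, but not the family issuing from the sonic point. We show separately that the latter is negligible, using a weight singular at the sonic point. This weight takes the place of the lower bound on Sobolev regularity in the inviscid theory \cite{JNRYZ,RZ2}.

Throughout, $C$ and $\theta$ denote positive constants independent of $\nu$.

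\section{Profiles and perturbation system}\label{s:profiles}

\subsection{Dressler waves}
Consider waves $(h,u)=(H,U)(x-qt)$, $q>0$. System \eqref{sv} is invariant under
$(h,u,x,t,\nu)\to(\mu^2h,\mu u,\mu^4x,\mu t,\mu^3\nu)$, so we may and do take $q=1/F$. The viscous term equals $-\nu h_{tx}$. Hence $U=c-q/H$ for a constant $c$, and
\be\label{prof}
\eps H''=P'(H)H'-G(H;c),\qquad \eps:=q\nu,
\ee
where
\[
P(h)=q^2\Big(\frac1h+\frac{h^2}2\Big),\qquad G(h;c)=1-\frac{(c-q/h)^2}{h}.
\]
For $\nu=0$, smooth passage through the sonic height $h=1$ requires $c=c_0:=1+q$. The profile $H_0$ then solves
\be\label{S0}
H_0'=S_0(H_0),\quad H_0(0)=1,\qquad
S_0(h):=\frac{G(h;c_0)}{P'(h)}=\frac{F^2h^2-(2F+1)h+1}{h(h^2+h+1)}.
\ee
Let $H_{\min}\in(1/F,1)$ be the larger zero of $S_0$. Fix $H_-\in(H_{\min},1)$, and define $H_+>1$ and $a_0,b_0>0$ by
\[
P(H_+)=P(H_-)=:P_*,\qquad H_0(-a_0)=H_-,\qquad H_0(b_0)=H_+.
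\]
The {\it Dressler wave} is the periodic extension of $H_0|_{(-a_0,b_0)}$. We write
\[
G_\pm=G(H_\pm;c_0),\qquad S_*=S_0(1)=F(F-2)/3,
\]
and note that $G_-<0<G_+$.

\subsection{Viscous waves}

\begin{definition}
A {\it viscous family} is a family of periodic solutions $H=H_\nu$ of \eqref{prof}, with $c=c_\nu$, such that $c_\nu\to c_0$, $\min H_\nu\to H_-$, and $\max H_\nu\to H_+$ as $\nu\to0$.
\end{definition}

The next lemma is in the spirit of \cite{H,KS}. We include a proof, since we need estimates on derivatives. Set $\ell:=\nu^{3/5}$ and $A:=P'(H)$.

\begin{lemma}\label{proflem}
There is a viscous family defined for all small $\nu$. For any viscous family and small $\nu$, $H$ takes the value $1$ twice per period. Translate so that $H(0)=1$, $H'(0)>0$, and let $-a<0<b$ be the adjacent points where $H=1$. Then $(a,b)\to(a_0,b_0)$, and:

{\rm(i)} $\|H-H_0\|_{C^k([-a+\ell,b-\ell])}\to0$ for every $k$.

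{\rm(ii)} $-C/\eps\le H'\le C$, and $\eps H'(b)\to P(1)-P_*<0$.

{\rm(iii)} $xA(x)\ge0$ on $[-a,b]$, and for each $\delta>0$, $|A|\ge\theta(\delta)$ on $[-a+C\eps,-\delta]\cup[\delta,b-C\eps]$.
\end{lemma}

\begin{proof}
Fix a compact interval $\cI\subset(H_{\min},\infty)$ containing $[H_-,H_+]$ in its interior, and a small $\delta_0>0$. For $c$ near $c_0$, $G$ has a single zero in $\cI$. So a closed orbit in the $(H,H')$ plane consists of one rising and one falling arc.

{\it Falling arc.} The quantity $v=P(H)-\eps H'$ satisfies $v'=G=O(1)$. By \eqref{prof},
\[
\eps|H'|'\ge\theta(|H'|+1)\ \text{ if }H\ge1+\delta_0,\qquad
\eps|H'|'\le-\theta(|H'|+1)\ \text{ if }H\le1-\delta_0.
\]
As long as $v=P_*+o(1)$, we have $|H'|\le C/\eps$, and $\eps H'\le-\theta$ where $|H-1|\le\delta_0$. It follows that the falling arc has length $O(\eps|\log\eps|)$, that $v=P_*+o(1)$ on all of it, and that its part in $|H-1|\le\delta_0$ has length $O(\eps)$.

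{\it Rising arc.} For each $N\ge2$ there are polynomials in $\eps$, $S^N=S_0+O(\eps)$ and $c^N=c_0+O(\eps)$, with
\[
P'S^N-G(\cdot\,;c^N)-\eps S^N\partial_hS^N=O(\eps^{N+1})\quad\text{in }C^\infty(\cI).
\]
Indeed, at each order one uses $\partial_cG(1;c_0)\neq0$ to make the remainder vanish at $h=1$, and then divides by $P'$. The deviation $y=H'-S^N(H)$ solves
\be\label{yeq}
\eps y'=\big(P'-\eps\partial_hS^N\big)(H)\,y+(c-c^N)\frac{c+c^N-2q/H}{H}+O(\eps^{N+1}),
\ee
where the fraction is bounded above and below by positive constants.

We claim that $|c-c^N|\le\eps^N$. If not, the forcing in \eqref{yeq} has one sign and is at least $\theta\eps^N$ in size. Since $y<0$ at both ends of the rising arc, $y<0$ throughout. Then $H'\le C$, so the portions $H\le1-\delta_0$ and $H\ge1+\delta_0$ both have length at least $\theta$. Integrate \eqref{yeq} forward over the first portion if the forcing is positive, and backward over the second if it is negative. In either case we reach a point where $y\ge\theta\eps^N-Ce^{-\theta/\eps}>0$, a contradiction.

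Now integrate \eqref{yeq} forward from the trough while $H\le1$, and backward from the crest while $H\ge1$. Over bounded distances $d$ from the starting point this gives
\be\label{ybd}
|y|\le Ce^{-\theta\min(d,\theta)/\eps}+C\eps^{N-1}.
\ee
Thus $H'\ge S_0(H)/2$ for $d\ge C\eps$, so that $H=1$ is reached within a bounded distance and \eqref{ybd} holds on the whole arc. On $[-a+\ell,b-\ell]$ we obtain $y=O(\eps^{N-1})$. Differentiating \eqref{yeq} gives, inductively, $\partial_x^ky=O(\eps^{N-1-k})$ there. Since $N$ is arbitrary, (i)--(iii) follow.

{\it Existence.} Take $N=2$ and $|c-c^N|\le\eps^N$, and follow the orbit through $H=1$, $v=P_*$ in both directions. By the estimates above, the forward orbit falls to a trough at height $H_-+o(1)$ and rises again to $H=1$, where $y=y^f(c)$. The backward orbit passes a crest at height $H_++o(1)$ and reaches $H=1$, where $y=y^b(c)$. For $c=c^N\pm\eps^N$, variation of constants in \eqref{yeq} gives $\pm y^f>0>\pm y^b$. So $y^f=y^b$ for some intermediate $c$, and that orbit is closed.
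\end{proof}

From now on we fix a viscous family, with period $X=a+b$, and take $\nu$ small.

\subsection{The eigenvalue system}
Let $L$ be the linearization of \eqref{sv} about the wave in the co-moving frame. Let $L_\xi$, $\xi\in[-\pi,\pi]$, be its restriction to functions that are multiplied by $z=e^{i\xi}$ under translation by $X$. For a perturbation $e^{\lambda t}(\tau,u)$, set
\[
\eta=-H^2\tau,\qquad m=u+q\tau,\qquad V=(A+\nu\lambda)\eta-\eps\eta'.
\]
Write $G_h=\partial_hG(H;c)$ and $E=2U/H=-\partial_cG(H;c)$. The eigenvalue equations become
\be\label{eig}
\begin{aligned}
\eps\eta'&=(A+\nu\lambda)\eta-V,\\
V'&=(G_h-2q\lambda H^{-2})\eta-(\lambda+E)m,\\
m'&=-\lambda H^{-2}\eta.
\end{aligned}
\ee
Let $M(\lambda)$ be the monodromy matrix of \eqref{eig} from $-a$ to $b$. The eigenvalues of $L_\xi$ are the zeros of $\det(M(\lambda)-e^{i\xi})$, counted with algebraic multiplicity, and their union over $\xi$ is the $L^2(\R)$ spectrum of $L$ \cite{G,JZN}. Eliminating $V$ gives
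\be\label{second}
\eps\eta''-(A+\nu\lambda)\eta'-B\eta=(\lambda+E)m,\qquad B:=2q\lambda H^{-2}+A'-G_h.
\ee

We will use repeatedly the following description of $\eta$ away from sonic points. Let $\delta>0$ and let $\nu|\lambda|$ be small. For $x\in[\delta,X-\delta]$,
\be\label{layer}
\eta(x)=\cK(x,b)\eta(b)-\frac1\eps\int_b^x\cK(x,y)V(y)\,dy,\qquad
\cK(x,y):=\exp\Big(\frac1\eps\int_y^x(A+\nu\lambda)\Big).
\ee
By Lemma \ref{proflem}(iii), $|\cK(x,y)|\le Ce^{-\theta|x-y|/\eps}$ for $y$ between $b$ and $x$. The same holds about $-a$.

\section{The inviscid determinant}\label{s:inviscid}

For $\nu=0$ we have $V=A_0\eta$ and
\be\label{inv}
A_0\eta'+B_0\eta=-(\lambda+E_0)m,\qquad m'=-\lambda H_0^{-2}\eta,
\ee
where the subscript denotes evaluation on $H_0$, $c_0$. At the sonic point,
\[
A_0(0)=0,\qquad A_0'(0)=1-2q>0,\qquad B_0(0)=2q\lambda,\qquad E_0(0)=2.
\]
Let $\Omega=\{\Re\lambda>-\min(1,(F-2)/4)\}$.

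\begin{lemma}\label{Wlem}
For $\lambda\in\Omega$, \eqref{inv} has exactly one locally Lipschitz solution with $\eta(0)=1$. It is analytic in $(x,\lambda)$, and $m(0)=-2q\lambda/(\lambda+2)$.
\end{lemma}

\begin{proof}
Existence is by the method of Frobenius, as in \cite{JNRYZ}: the recursion for the $j$th Taylor coefficient, $j\ge1$, has the nonzero factor $j(1-2q)+2q\lambda$. For any Lipschitz solution, letting $x\to0$ gives $2q\lambda\eta(0)=-(\lambda+2)m(0)$. Suppose $\eta(0)=0$, and let $Q=\sup_{|x|\le\delta}|\eta'|$. Then
\[
x\eta'+\beta\eta=O(Qx^2),\qquad \beta=2\lambda/(F-2),\quad \Re\beta>-1/2.
\]
Integrating $(|x|^\beta\eta)'$ from $0$ gives $\eta=O(Qx^2)$, hence $\eta'=O(Q|x|)$. So $Q=0$ for small $\delta$.
\end{proof}

Let $W=(V,m)^T$ correspond to this solution. Set $\Xi(h)=(G(h;c_0)+2q\lambda/h,\ \lambda/h)^T$ and
\be\label{Delta}
\Delta(\lambda,z):=\det\big(\Xi(H_-)-\Xi(H_+),\ W(b_0)-zW(-a_0)\big).
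\ee

\begin{remark}\label{euler}
Up to normalization, this is the Evans-Lopatinsky determinant of \cite{JNRYZ}, which is written there in Eulerian coordinates. Indeed, the Eulerian perturbation of the height is $\eta-H_0H_0'm/\lambda$, which is analytic and nontrivial also at $\lambda=0$. After subtracting $c_0$ times the first component from the second, the Eulerian flux perturbation is $(H_0m,\ V-2qm-H_0Gm/\lambda)$. The Eulerian jump vector becomes $(\lambda(H_+-H_-),\ H_-G_--H_+G_+)$. Expanding, one finds that the Eulerian determinant equals $-H_+H_-\Delta$.
\end{remark}

The next lemma recovers, in our notation, the factorization and the subharmonic index of \cite{JNRYZ}.

\begin{lemma}\label{signlem}
We have $\Delta=\lambda\hat\Delta$, with $\hat\Delta$ analytic and $\hat\Delta(0,z)=(1-z)d_*/S_*$, where
\be\label{dstar}
d_*:=G_-\Big(\frac1{H_+}-\frac{F+1}3\Big)-G_+\Big(\frac1{H_-}-\frac{F+1}3\Big).
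\ee
Moreover, $\Re\Delta(\lambda,z)<0$ for $|z|=1$ and $\lambda$ real and large.
\end{lemma}

\begin{proof}
At $\lambda=0$ we have $\eta=H_0'/S_*$, $V=G(H_0;c_0)/S_*$, and $m=0$. Integrating the $m$-equation gives $\partial_\lambda m|_{\lambda=0}=(H_0^{-1}-(F+1)/3)/S_*$. Substitution in \eqref{Delta} proves the first claim.

Let $\lambda>0$. Then $\eta>0>m$ on $[0,b_0]$, since at a first zero of $\eta$ we would have $A_0\eta'=-(\lambda+E_0)m>0$. Thus $V(b_0)>0>m(b_0)$, and $\Delta(\lambda,0)\le-\theta\lambda|W(b_0)|$ for large $\lambda$.

In the variables $(\tau,u)$, the acoustic flux $\cF=\frac q2(q^2H_0^3\tau^2+u^2)+q^2H_0^3\tau u$ satisfies
\[
\cF'=\lambda(q^2H_0^3\tau^2+u^2)+O(\tau^2+u^2)\ge\theta\lambda|\cF|
\]
for large $\lambda$. Also, $\cF(0)=qm(0)^2/2>0$, and the form $\cF$ is positive definite where $H_0<1$. Hence $|W(-a_0)|^2\le C\cF(0)\le Ce^{-\theta\lambda}|W(b_0)|^2$, so the term $\Delta(\lambda,0)$ dominates.
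\end{proof}

\begin{definition}\label{Sdef}
The Dressler wave is {\it diffusively spectrally stable} if:

(S1) $\hat\Delta(\lambda,e^{i\xi})\ne0$ for $\Re\lambda\ge0$, $\xi\in[-\pi,\pi]$, $(\lambda,\xi)\ne(0,0)$.

(S2) $\partial_\lambda\hat\Delta(0,1)\ne0$, and the root $\lambda_0(\xi)$ of $\hat\Delta(\cdot,e^{i\xi})$ with $\lambda_0(0)=0$ satisfies $\Re\lambda_0(\xi)\le-\theta\xi^2$ for small $\xi$.

It is {\it spectrally unstable} if $\Delta(\lambda,e^{i\xi})=0$ for some $\Re\lambda>0$ and real $\xi$.
\end{definition}

By Lemma \ref{signlem}, the real function $\hat\Delta(\cdot,-1)$ equals $2d_*/S_*$ at $0$ and is negative near $+\infty$. Therefore
\be\label{dsign}
\text{(S1) implies }d_*<0,\qquad\text{and }d_*>0\text{ implies spectral instability.}
\ee

\section{Uniform damping estimates}\label{s:damping}

\begin{proposition}\label{hf}
There are $R,\theta_0>0$ such that, for all small $\nu$, $L$ has no spectrum in $\{\Re\lambda\ge-\theta_0,\ |\lambda|\ge R\}$.
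\end{proposition}

In this section $(\eta,V,m)$ is a nonzero solution of \eqref{eig} with multiplier $|z|=1$ and $\Re\lambda\ge-1$. Integrals and $L^2$ norms $\|\cdot\|$ are over one period unless indicated.

\subsection{The energy identity}
Set $n=qm-V+\nu\lambda\eta$ and $\sigma=G_h\eta-Em$. Using $AH^2=q^2(H^3-1)$, we find from \eqref{eig} that
\[
\lambda m-qm'-n'-\nu(H^2m')'=\sigma,\qquad
\lambda n-qn'-q^2H^3m'=q\sigma.
\]
Multiply by $\bar m$ and $\bar n/(q^2H^3)$ respectively, add, and integrate. This gives
\be\label{energy}
\Re\lambda\int\Big(|m|^2+\frac{|n|^2}{q^2H^3}\Big)+\cD+\frac1{2q}\int(H^{-3})'|n|^2
=\Re\int\sigma\Big(\bar m+\frac{\bar n}{qH^3}\Big),
\ee
where $\cD:=\nu\|Hm'\|^2=\nu|\lambda|^2\|\eta/H\|^2$. The coefficient $(H^{-3})'$ is large only in the shock layer, where it is positive: by Lemma \ref{proflem}(ii), $(H^{-3})'\ge-C$.

\begin{lemma}\label{sqrtlem}
For small $\nu$, we have $\nu|\lambda|^2\le C$.
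\end{lemma}

\begin{proof}
We may assume $|\lambda|$ large. Test the second equation of \eqref{eig} with $\bar m$ and the first with $\bar V$, and integrate by parts:
\[
\|m\|^2\le C\|\eta\|(\|V\|+\|\eta\|),\qquad
\|V\|^2\le C(1+\nu|\lambda|)\|\eta\|(\|V\|+\|\eta\|+\|m\|).
\]
Hence $\|m\|+\|V\|+\|n\|\le C(1+\nu|\lambda|)\|\eta\|$, and in particular $\eta\ne0$. Now \eqref{energy} gives $\nu|\lambda|^2\le C(1+\nu^2|\lambda|^2)$, and the last term can be absorbed.
\end{proof}

Suppose that Proposition \ref{hf} fails. Then there is a sequence of solutions with
\be\label{seq}
\nu\to0,\quad|\lambda|\to\infty,\quad\liminf\Re\lambda\ge0,\quad\nu|\lambda|^2\le C,\qquad
\|m\|^2+\|V\|^2+\cD=1.
\ee
Along it, $\ell|\lambda|\to0$ and $\|\nu\lambda\eta\|\le C\sqrt\nu$. We split a period into $J$ and $\cZ$, and introduce a slightly larger interval $J^*$:
\[
J=[-a+2\ell,b-2\ell],\qquad \cZ=[b-2\ell,b+2\ell],\qquad J^*=[-a+\ell,b-\ell].
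\]

\subsection{The shock layer}

\begin{lemma}\label{zonelem}
Along \eqref{seq}, $\|\eta\|_{L^2(J^*\setminus J)}\le C$ and
\[
\int_\cZ\big(|m|^2+|V|^2+|n|^2+|\eta|(|m|+|n|)\big)\to0.
\]
\end{lemma}

\begin{proof}
Write \eqref{layer} as $\eta=\eta^f+\eta^s$, with $\eta^f=\cK(\cdot,b)\eta(b)$. By Young's inequality, $\eta^s$ is bounded in $L^2([\delta,X-\delta])$. Since $|\cK(x,b)|\ge\theta$ for $|x-b|\le\eps$,
\[
\eps|\eta(b)|^2\le C(\|\eta\|^2+1)\le C/(\nu|\lambda|^2).
\]
Thus $\|\eta^f\|_{L^1}\le C\eps|\eta(b)|\le C/|\lambda|$, and $\eta^f$ is negligible at distance $\ge\ell$ from $b$. This gives the first claim.

On the interval $|x-b|\le1/|\lambda|$, which contains $\cZ$, the mean of $|(V,m)|$ is $O(|\lambda|^{1/2})$. Its variation there is at most $C|\lambda|\int(|\eta^f|+|\eta^s|+|m|)\le C|\lambda|^{1/2}$. So $V$, $m$, and hence $\eta^s$, are $O(|\lambda|^{1/2})$ on $\cZ$. The integral in the statement is therefore bounded by
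\[
C\big(\ell|\lambda|+|\lambda|^{-1/2}+\nu|\lambda|\|\eta\|^2+\|\nu\lambda\eta\|^2\big)\to0.\qedhere
\]
\end{proof}

\subsection{The sonic point}
Set $w=H^{3/2}$ and $\kappa_0=1/(q(1+w))$. The acoustic wave that crosses the shocks is characterized to leading order by $m'=\lambda\kappa_0m$. The next lemma says that no other wave is present.

\begin{lemma}\label{soniclem}
Along \eqref{seq}, $\eta+H^2\kappa_0m\to0$ and $\eps\eta'\to0$ in $L^2(J)$.
\end{lemma}

\begin{proof}
{\it Step 1: factorization.} For a function $\kappa$ on $J^*$, put
\[
\chi=\eta+H^2\kappa m,\qquad \alpha_0=H^2\kappa,\qquad \alpha_{j+1}=\alpha_j'+\lambda\kappa\alpha_j.
\]
Then $m'=\lambda\kappa m-\lambda H^{-2}\chi$, and \eqref{second} becomes
\be\label{chieq}
\eps\chi''-(A+A_1)\chi'-(\lambda\mu+\gamma)\chi=\cR m.
\ee
Here $A_1=\nu\lambda-\eps\lambda\kappa$, $\ \mu=A\kappa_0+2qH^{-2}=qH^{-2}(1+w)>0$, and
\[
\begin{aligned}
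\gamma&=\lambda A(\kappa-\kappa_0)+\nu\lambda^2\kappa+A'-G_h-\eps\lambda\kappa'-\eps\lambda\alpha_1H^{-2},\\
\cR&=\eps\alpha_2-(A+\nu\lambda)\alpha_1-B\alpha_0+\lambda+E
=\lambda(1-AH^2\kappa^2-2q\kappa)+\cR_1[\kappa].
\end{aligned}
\]
The term $\cR_1[\kappa]$ is a polynomial in $\kappa,\kappa',\kappa''$. Its coefficients are bounded in every $C^k(J^*)$, by Lemma \ref{proflem}(i) and $\nu|\lambda|^2\le C$. The factor multiplying $\lambda$ vanishes at $\kappa=\kappa_0$, with $\kappa$-derivative $-2qw$. So, for
\[
\kappa=\kappa_0+\frac1{\lambda w}\Big(\frac{\cR_1[\kappa_0]}{2q}+\Pi\Big),
\]
we have $\cR=-2q\Pi+\lambda^{-1}\cR_2[\Pi]$, with $\cR_2$ of the same type as $\cR_1$.

Let $s$ be an integer to be fixed below. By contraction, there is a polynomial $\Pi=O(1/|\lambda|)$ of degree less than $s$ such that $2q\lambda\Pi$ is the Taylor polynomial of $\cR_2[\Pi]$ at $x=0$ of that order. With this choice, far enough along the sequence,
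\be\label{coef}
|\cR|\le C_s|x|^s/|\lambda|,\qquad |A_1|\le C\nu|\lambda|\le C\sqrt\nu,\qquad|\gamma|\le C,
\ee
where $C$ is independent of $s$.

{\it Step 2: weighted estimate.} Let $r=(\nu|\lambda|)^{1/2}\to0$ and $\omega=\omega_0\vartheta$, where $\omega_0=(x^2+r^2)^{-s}$. The cutoff $\vartheta$ equals $1$ on $J$ and decreases to $0$ across each component of $J^*\setminus J$, as a rescaled copy of a fixed smooth monotone function on $\R$. Since $|\vartheta''|^2\le C\ell^{-3}|\vartheta'|$, for any $\delta>0$ we have
\be\label{glaeser}
\eps|\vartheta''|\le\delta|\vartheta'|+C_\delta\,\eps^2\ell^{-3},\qquad \eps^2\ell^{-3}=O(\nu^{1/5}).
\ee
Multiply \eqref{chieq} by $-\omega\bar\chi$, integrate over $J^*$, and take real parts. By \eqref{coef},
\[
\frac\eps2\int\omega|\chi'|^2-\frac12\int\big((A\omega)'+\eps\omega''\big)|\chi|^2
\le C_0\int\omega|\chi|^2+\int\omega|\cR m|^2,
\]
with $C_0$ independent of $s$. The last term is $O(|\lambda|^{-2})$. Since $xA\ge\theta x^2$ on $J^*$,
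\[
-\tfrac12(A\omega)'\ge\Big(\frac{s\theta x^2}{x^2+r^2}-C\Big)\omega+\theta\omega_0|\vartheta'|,
\qquad
\eps|\omega''|\le\frac{C_s}{|\lambda|}\omega+C_s\eps(|\vartheta'|+|\vartheta''|)\omega_0 .
\]
The terms involving derivatives of $\vartheta$ are handled by \eqref{glaeser}, because $\|\chi\|_{L^2(J^*\setminus J)}\le C$ by Lemma \ref{zonelem}. Fixing $s$ large, we obtain
\be\label{outer}
\frac\eps2\int\omega|\chi'|^2+\int\omega|\chi|^2\le C\int_{|x|\le r}\omega|\chi|^2+o(1).
\ee

{\it Step 3: the viscous core.} Let $\zeta$ be a cutoff equal to $1$ on $|x|\le r$ and supported in $|x|\le2r$, with $|\zeta'|\le C/r$. On its support, $|A|+|A_1|+\eps|\zeta'|\le Cr$. Multiply \eqref{chieq} by $\zeta^2\bar\chi$, integrate, and take absolute values. Using $\mu\ge\theta$, Young's inequality, and $r^2/|\lambda|=\nu$, we get
\[
|\lambda|\int_{|x|\le r}|\chi|^2\le C\int_{|x|\le2r}\big(\eps|\chi'|^2+|\cR m|^2\big).
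\]
The weight $\omega$ varies by a bounded factor on $|x|\le2r$, and $|\lambda|\to\infty$. So the integral on the right of \eqref{outer} can be absorbed, and $\chi,\ \sqrt\eps\chi'\to0$ in $L^2(J)$. Both claims follow, since $\kappa\to\kappa_0$ in $C^1(J)$ and $\eps\|m'\|\le C\sqrt\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{hf}}
By Lemma \ref{soniclem} and the first equation of \eqref{eig}, in $L^2(J)$,
\[
\eta=-H^2\kappa_0m+o(1),\qquad V=-q(w-1)m+o(1),\qquad n=qwm+o(1).
\]
Moreover, $G_hH^2\kappa_0+E=(U^2/q+2U\sqrt H)/(1+w)$. Insert these in \eqref{energy}, using Lemma \ref{zonelem} and $(H^{-3})'\ge-C$ on $\cZ$. The result is
\be\label{final}
\cD+\int_J\frac1w\Big(\frac{U^2}q+2U\sqrt H-qw'\Big)|m|^2\le o(1).
\ee
The coefficient is uniformly positive. To see this, it suffices by Lemma \ref{proflem}(i) to evaluate it on the Dressler wave, where $U=q((F+1)H_0-1)/H_0$. For $h>1/F$, the numerator of $S_0(h)$ in \eqref{S0} is less than $((F+1)h-1)^2$, the difference being $(2F+1)h^2-h$. Hence
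\[
qw'=\tfrac32q\sqrt{H_0}\,S_0(H_0)\le\frac{3H_0^{3/2}}{2(H_0^2+H_0+1)}\,\frac{U^2}q\le\frac34\,\frac{U^2}{q}.
\]
Thus \eqref{final} gives $\cD\to0$ and $m,V\to0$ in $L^2(J)$. Together with Lemma \ref{zonelem}, this contradicts the normalization in \eqref{seq}. \qed

\section{Bounded frequencies}\label{s:bounded}

\subsection{Convergence of the Evans function}
To a solution of \eqref{eig} on $[-a,b]$ we associate the three numbers
\[
\beta_0=\eta(0),\qquad\beta_+=\eta(b)/H'(b),\qquad\beta_-=\eta(-a)/H'(b).
\]
Recall that $H'(-a)=H'(b)$.

\begin{lemma}\label{compact}
Let $\nu\to0$ and $\lambda_\nu\to\lambda\in\Omega$. Consider solutions for which $(V,m)$ is uniformly bounded on $[-a,b]$ and $\beta_0,\beta_\pm$ converge. Denoting the limits by the same letters,
\be\label{ends}
\begin{aligned}
(V,m)^T(b)&\to\beta_0W(b_0)+\beta_+\big(\Xi(1)-\Xi(H_+)\big),\\
(V,m)^T(-a)&\to\beta_0W(-a_0)+\beta_-\big(\Xi(1)-\Xi(H_-)\big).
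\end{aligned}
\ee
If all three limits vanish, then $(V,m)\to0$ uniformly on $[-a,b]$.
\end{lemma}

\begin{proof}
By \eqref{prof}, the function $\eta-\beta_+H'$ solves the first equation of \eqref{eig} with $V$ replaced by the bounded function $V-\beta_+(G+\nu\lambda_\nu H')$, and it vanishes at $b$. By \eqref{layer}, $\eta=\beta_+H'+O(1)$ on $[\delta,b]$, for each $\delta>0$. The last two equations of \eqref{eig} then show that
\be\label{lip}
(V,m)^T-\beta_+\big(G(H;c)+2q\lambda_\nu/H,\ \lambda_\nu/H\big)^T\ \text{ is uniformly Lipschitz on }[\delta,b].
\ee
The analogous statements hold on $[-a,-\delta]$, with $\beta_-$.

Next, let $\psi=\eta'$. By \eqref{second}, $\eps\psi'=(A+\nu\lambda_\nu)\psi+O(1)$ on $[\delta,b-\delta]$, and $\eps\psi=O(1)$ there. Integrating backward gives $\psi=O(1)$ on $[\delta,b-2\delta]$. Likewise, $\psi=O(1)$ on $[-a+2\delta,-\delta]$. On $[-\delta,\delta]$, we differentiate \eqref{second}:
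\[
\eps\psi''-(A+\nu\lambda_\nu)\psi'-(B+A')\psi=O(|\eta|+|m|).
\]
Here $\Re(B+A')\ge(1-2q)/4$ if $\delta$ is small, by the definition of $\Omega$. At an interior maximum of $|\psi|$ we have $\Re(\bar\psi\psi')=0$ and $\Re(\bar\psi\psi'')\le-|\psi'|^2$. At such a point, therefore,
\[
\Big(\frac{1-2q}4-\frac{\nu^2|\lambda_\nu|^2}{4\eps}\Big)|\psi|\le C(|\eta|+|m|)\le C\Big(1+\delta\max_{[-\delta,\delta]}|\psi|\Big),
\]
with $C$ independent of $\delta$. For small $\delta$, this bounds $\psi$ on $[-\delta,\delta]$.

So subsequences of $(\eta,V,m)$ converge locally uniformly on $(-a_0,b_0)$ to locally Lipschitz solutions of \eqref{inv}, with $V=A_0\eta$. By Lemma \ref{Wlem}, the limit of $(V,m)^T$ is $\beta_0W$. Now \eqref{lip} gives both conclusions.
\end{proof}

Let $\lambda$ range over a compact subset of $\Omega$. Arguing by contradiction with the last statement of Lemma \ref{compact}, we obtain, for small $\nu$,
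\[
\sup_{[-a,b]}|(V,m)|\le C(|\beta_0|+|\beta_+|+|\beta_-|).
\]
Thus $(\beta_0,\beta_+,\beta_-)$ are coordinates on the three-dimensional solution space. Let $Y=(Y_0,Y_+,Y_-)$ be the dual basis, viewed as a fundamental matrix with rows $\eta,V,m$. It is analytic in $\lambda$ and real for real $\lambda$. Define
\[
D_\nu(\lambda,z):=\frac{\det\big(Y(b)-zY(-a)\big)}{H'(b)}=\frac{\det Y(-a)}{H'(b)}\,\det(M(\lambda)-z).
\]
The zeros of $D_\nu(\cdot,e^{i\xi})$ are the eigenvalues of $L_\xi$, with multiplicity.

\begin{proposition}\label{conv}
As $\nu\to0$, $D_\nu(\lambda,z)\to z\Delta(\lambda,z)$ uniformly on compact subsets of $\Omega\times\C$.
\end{proposition}

\begin{proof}
Divide the first row by $H'(b)$. By \eqref{ends}, the matrix converges to
\[
\begin{pmatrix}0&1&-z\\ W(b_0)-zW(-a_0)&\ \Xi(1)-\Xi(H_+)\ &-z(\Xi(1)-\Xi(H_-))\end{pmatrix},
\]
whose determinant is $z\Delta$.
\end{proof}

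\subsection{The Evans function at the origin}
Define
\be\label{Ipm}
I_+=\int_1^{H_+}\frac{P'(h)}{S_0(h)}\,dh,\qquad I_-=\int_{H_-}^1\frac{|P'(h)|}{S_0(h)}\,dh .
\ee

\begin{lemma}\label{origin}
There are $k_\pm=k_\pm(\nu)>0$, with $\eps\log k_\pm\to-I_\pm$, such that
\be\label{D0}
D_\nu(0,z)=-(z-1)^2(k_+z-k_-),\qquad\partial_\lambda D_\nu(0,1)=0.
\ee
Moreover, $\dim\ker L_0=1$.
\end{lemma}

\begin{proof}
Let $\lambda=0$ and $\varphi(x)=\eps^{-1}\int_0^xA$. Then $m$ is constant, $Z=(H',G,0)^T$ is a periodic solution, and $\det Y(x)=e^{\varphi(x)}\det Y(0)$. The eigenvalues of $M(0)$ are thus $1$, $1$, and $e^{\varphi(b)-\varphi(-a)}$. This gives the first identity in \eqref{D0}, with
\[
k_+=e^{\varphi(-a)}\frac{\det Y(0)}{H'(b)},\qquad k_-=e^{\varphi(b)}\frac{\det Y(0)}{H'(b)}.
\]

To compute $\det Y(0)$, consider the Wronskian $\rho=H'V-G\eta$. It satisfies $\rho'=A\rho/\eps-EH'm$, so that
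\be\label{melnikov}
e^{-\varphi(b)}\rho(b)-e^{-\varphi(-a)}\rho(-a)=-Km,\qquad K:=\int_{-a}^be^{-\varphi}EH'\,dx.
\ee
By Lemma \ref{proflem} and Laplace's method, $K\sim2S_*\sqrt{2\pi\eps/(1-2q)}>0$.

Let $\rho_\pm$, $m_\pm$ correspond to $Y_\pm$. The first row of $Y(0)$ is $(1,0,0)$, so
\[
H'(0)\det Y(0)=\rho_+(0)m_--\rho_-(0)m_+.
\]
The expression $e^{-\varphi}(\rho_+m_--\rho_-m_+)$ is independent of $x$. Evaluating it at $b$, and substituting for $m_\pm$ from \eqref{melnikov}, we get
\[
KH'(0)\det Y(0)=e^{-\varphi(b)-\varphi(-a)}\big(\rho_+(b)\rho_-(-a)-\rho_-(b)\rho_+(-a)\big).
\]
By \eqref{ends} and $G(1;c_0)=0$,
\[
\frac{\rho_+(b)}{H'(b)}\to-G_+,\qquad\frac{\rho_-(-a)}{H'(b)}\to-G_-,\qquad
\frac{\rho_-(b)}{H'(b)},\ \frac{\rho_+(-a)}{H'(b)}\to0.
\]
Consequently,
\[
k_+\sim\frac{H'(b)G_+G_-}{KS_*}\,e^{-\varphi(b)},\qquad
k_-\sim\frac{H'(b)G_+G_-}{KS_*}\,e^{-\varphi(-a)}.
\]
The common prefactor is positive, since $H'(b)<0$ and $G_+G_-<0$, and it is of order $\eps^{-3/2}$. Finally, $\eps\varphi(b)\to I_+$ and $\eps\varphi(-a)\to I_-$.

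For the second identity in \eqref{D0}, apply $M(\lambda)-\mathrm{Id}$ to a fixed basis whose first vector is $Z(-a)$. The first column and the $m$-row of the resulting matrix are $O(\lambda)$. Their common entry is $-\lambda\int_{-a}^bH'H^{-2}\,dx+O(\lambda^2)=O(\lambda^2)$. So the determinant is $O(\lambda^2)$.

Lastly, a periodic solution at $\lambda=0$ has $\beta_+=\beta_-$, hence is a combination of $Z$ and $Y_0$. But $Y_0$ is not periodic, since by \eqref{ends} its $V$-components at $b$ and $-a$ tend to $G_+/S_*$ and $G_-/S_*$.
\end{proof}

\section{Conclusion and applications}\label{s:conclusion}

Combining Proposition \ref{conv} with the exact information of Lemma \ref{origin}, we first describe what becomes of the inviscid kernel.

\begin{theorem}[Unfolding of the kernel]\label{loop}
Let $F>2$ and $H_-\in(H_{\min},1)$, and suppose $d_*\ne0$. For any viscous family and small $\nu$, $L_\xi$ has an eigenvalue $\lambda_1(\xi)$, analytic and $2\pi$-periodic in $\xi$, such that
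\be\label{loopeq}
\begin{aligned}
\lambda_1(\xi)&=-\frac{S_*}{d_*}\Big(k_+(e^{i\xi}-1)+k_-(e^{-i\xi}-1)\Big)(1+o(1)),\\
\Re\lambda_1(\xi)&=\frac{S_*}{d_*}(k_++k_-)(1-\cos\xi)(1+o(1))
\end{aligned}
\ee
as $\nu\to0$, uniformly in $\xi$. Here $k_\pm>0$ and $\nu\log k_\pm\to-FI_\pm$, with $d_*$ and $I_\pm$ given by \eqref{dstar} and \eqref{Ipm}.
\end{theorem}

\begin{proof}
By \eqref{D0}, we may write
\[
D_\nu(\lambda,z)=\lambda^2\cA_\nu(\lambda,z)+\lambda(z-1)\cB_\nu(z)-(z-1)^2(k_+z-k_-),
\]
with $\cA_\nu$, $\cB_\nu$ analytic. By Proposition \ref{conv}, Lemma \ref{signlem}, and Cauchy's formula, these converge locally uniformly, and $\cB_\nu(z)\to-zd_*/S_*$. Substituting $\lambda=(z-1)\Lambda$ and dividing by $(z-1)^2$, we arrive at
\be\label{blowup}
\Lambda\big(\cB_\nu(z)+\Lambda\,\cA_\nu((z-1)\Lambda,z)\big)=k_+z-k_-.
\ee
The right side tends to zero. For $z$ in a closed annulus about the unit circle, $\Lambda=0$ is a simple root of the limiting equation. By Rouch\'e's theorem, \eqref{blowup} has a unique root $\Lambda_1(z)$ near $0$. It is analytic in $z$ and tends to $0$ uniformly. Reading \eqref{blowup} again,
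\[
\Lambda_1(z)=-\frac{S_*}{d_*}\,\frac{k_+z-k_-}{z}\,(1+e_\nu(z)),
\]
where $e_\nu$ is analytic, tends to $0$ uniformly, and satisfies $e_\nu(\bar z)=\overline{e_\nu(z)}$. With $\lambda_1=(z-1)\Lambda_1$, this is the first line of \eqref{loopeq}.

The function $\Im e_\nu(e^{i\xi})$ vanishes at $\xi=0$ and $\xi=\pi$, so by Cauchy's estimates it is $o(1)|\sin\xi|$. The large parenthesis in the first line of \eqref{loopeq} equals
\[
-(k_++k_-)(1-\cos\xi)+i(k_+-k_-)\sin\xi.
\]
Since $\sin^2\xi\le2(1-\cos\xi)$, the second line follows.
\end{proof}

\subsection{Spectral and nonlinear stability}
Recall from \cite{JZN,JNRZ,BJNRZ} that a viscous roll wave is {\it diffusively spectrally stable} if:

(D1) The spectrum of $L$ lies in $\{\Re\lambda<0\}\cup\{0\}$.

(D2) For some $\theta_\nu>0$, the spectrum of $L_\xi$ lies in $\{\Re\lambda\le-\theta_\nu\xi^2\}$ for all $\xi\in[-\pi,\pi]$.

(D3) $\lambda=0$ is an eigenvalue of $L_0$ of algebraic multiplicity two.

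\begin{theorem}[Stability]\label{main}
Let $F>2$ and $H_-\in(H_{\min},1)$, and consider any viscous family converging to the corresponding Dressler wave.

{\rm(i)} If the Dressler wave is diffusively spectrally stable, then for all small $\nu$ the viscous wave satisfies {\rm(D1)--(D3)}. The two spectral curves through the origin are analytic, and $\lambda_1'(0)\ne\lambda_2'(0)$.

{\rm(ii)} If the Dressler wave is spectrally unstable, then for all small $\nu$, $L$ has spectrum in $\Re\lambda\ge\theta$, with $\theta>0$ independent of $\nu$. This is so, in particular, whenever $d_*>0$, hence whenever $H_-\ge3/(F+1)$.
\end{theorem}

\begin{proof}
By Lemma \ref{signlem}, $\Delta(\cdot,z)\not\equiv0$ for $|z|=1$. So (ii) follows from Proposition \ref{conv}, Hurwitz's theorem, \eqref{dsign}, and \eqref{dstar}.

For (i), \eqref{dsign} gives $d_*<0$. By Theorem \ref{loop}, $\Re\lambda_1(\xi)\le-\theta_\nu\xi^2$ on $[-\pi,\pi]$.

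By (S2) and $d_*\ne0$, we have $\lambda_0'(0)\neq0$. For complex $\xi$ near $0$, the limit of \eqref{blowup} therefore has a second simple root, $\lambda_0(\xi)/(e^{i\xi}-1)\ne0$. It persists as a root $\Lambda_2$ of \eqref{blowup}. This yields an eigenvalue $\lambda_2=(e^{i\xi}-1)\Lambda_2$, which converges to $\lambda_0$ uniformly on a fixed complex neighborhood of $\xi=0$. For real $\xi$, $\Re\lambda_2$ is even and vanishes at $0$. So, by (S2) and convergence of derivatives, $\Re\lambda_2(\xi)\le-\theta\xi^2/2$ for $|\xi|\le\xi_0$, with $\xi_0$ independent of $\nu$. Also, $\lambda_1'(0)\to0$, while $\lambda_2'(0)\to\lambda_0'(0)\neq0$.

It remains to see that no other spectrum comes near the closed right half-plane. By Proposition \ref{hf}, we need only consider $|\lambda|\le R$. Choose $r_0$, and decrease $\xi_0$, so that for $|\xi|\le\xi_0$ the only zeros of $\Delta(\cdot,e^{i\xi})$ in $|\lambda|\le r_0$ are $0$ and $\lambda_0(\xi)$, with $|\lambda_0(\xi)|\le r_0/2$. By (S1) and compactness, there is $\theta_1>0$ such that $\hat\Delta\ne0$ on
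\[
\{\Re\lambda\ge-\theta_1,\ |\lambda|\le R\}\cap\{|\lambda|\ge r_0\text{ or }|\xi|\ge\xi_0\}.
\]
Now apply Proposition \ref{conv} and Rouch\'e's theorem. For $|\xi|\le\xi_0$, $D_\nu(\cdot,e^{i\xi})$ has exactly two zeros in $|\lambda|\le r_0$, and they are $\lambda_1$ and $\lambda_2$. For $|\xi|\ge\xi_0$, it has exactly one zero near the origin, namely $\lambda_1$. All its other zeros with $|\lambda|\le R$ lie in $\Re\lambda<-\theta_1$. This proves (D1)--(D3).
\end{proof}

\begin{corollary}[Nonlinear stability]\label{nonlinear}
In case {\rm(i)} of Theorem \ref{main}, fix $\nu$ small and let $\bar{\mathbf u}=(1/H,U)$. There are $\delta_\nu,C_\nu>0$ with the following property. If
$E_0:=\|\mathbf u_0-\bar{\mathbf u}\|_{L^1(\R)\cap H^4(\R)}\le\delta_\nu$,
then the solution $\mathbf u=(\tau,u)$ of \eqref{sv} with data $\mathbf u_0$ exists for all $t>0$, and there is a phase $\psi(x,t)$ such that, for $2\le p\le\infty$,
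\[
\big\|\mathbf u(\cdot,t)-\bar{\mathbf u}(\cdot-qt-\psi(\cdot,t))\big\|_{L^p(\R)}\le C_\nu E_0(1+t)^{-\frac12(1-1/p)},
\qquad\|\psi(\cdot,t)\|_{L^\infty(\R)}\le C_\nu E_0.
\]
\end{corollary}

\begin{proof}
This is the conclusion of the main theorem of \cite{JZN}. That theorem assumes (D1)--(D3), $\lambda_1'(0)\ne\lambda_2'(0)$, $\dim\ker L_0=1$, full rank of the periodicity condition for \eqref{prof} with respect to the wave parameters, and a slope condition. The slope condition was removed in \cite{RZ1}. The first three assumptions hold by Theorem \ref{main} and Lemma \ref{origin}.

For the rank condition, note that varying the period displaces the endpoint of the orbit in the tangential direction. Varying $c$ corresponds to a solution of \eqref{eig} with $\lambda=0$, $m=1$, and $\rho(-a)=0$. By \eqref{melnikov}, it displaces the endpoint transversally, since $\rho(b)=-Ke^{\varphi(b)}\ne0$.
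\end{proof}

\begin{remark}
The leading term of \eqref{loopeq} is the symbol of the lattice equation
\[
\dot y_j=-\frac{S_*}{d_*}\big(k_+(y_{j+1}-y_j)+k_-(y_{j-1}-y_j)\big).
\]
So, at the linear level, irregularities of the wave train that are stationary when $\nu=0$ are smoothed out when $d_*<0$, but only on the time scale $e^{F\min I_\pm/\nu}$. For this reason one should not expect the constant $C_\nu$ in Corollary \ref{nonlinear} to be uniform in $\nu$, and we make no such claim. Nor does Theorem \ref{main} decide stability near marginal Dressler waves, which are neither unstable nor diffusively stable.
\end{remark}

\end{document}
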